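\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathcal Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\ee}{\varepsilon}
\newcommand{\wT}{\widetilde T}
\newcommand{\vv}{\mathbf v}
\newcommand{\hf}{\tfrac12}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Quadratic characters with non-negative partial sums]{Infinitely many quadratic characters have non-negative partial sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that there are infinitely many primitive quadratic characters $\chi$ such that $\sum_{n\le N}\chi(n)\ge0$ for every $N$. The number of such characters with conductor at most $X$ is $X^{1-o(1)}$.
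\end{abstract}
\maketitle

\section{Introduction}

Fekete observed that the $L$-function of a quadratic character $\chi$ modulo $q$ has no positive zero if the polynomial $\sum_{n<q}\chi(n)z^n$ is positive on $(0,1)$. By partial summation, this happens whenever
\[
S(N)=\sum_{n\le N}\chi(n)
\]
is non-negative for every $N$. Many characters of small conductor have this last property, but Baker and Montgomery \cite{BM} showed that they have density zero. Quantitative upper bounds were given by Kalmynin \cite{Kal} and by Klurman, Lamzouri and Munsch \cite{KLM}, and stronger ones have been announced by Angelo, Soundararajan and Xu.

It has remained open whether there are infinitely many such characters; see \cite{Talk}, and \cite{Kal} for prime conductors. Conrey and Soundararajan \cite{CS} proved the weaker property $L(\sigma,\chi)>0$ on $[0,1]$ for a positive proportion of the characters $\chi_{-8d}$. In \cite{KLM} one finds many Fekete polynomials with no zero in $(0,1-(\log q)^{-\sqrt e+\ee})$. For random multiplicative functions, Kucheriaviy \cite{Kuc} and Angelo and Xu \cite{AX2} studied the effect of fixing the values at small primes. We answer the question affirmatively.

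\begin{theorem}\label{thm:main}
Let $\ee>0$ and let $X$ be large. There are at least $X^{1-\ee}$ odd squarefree $d\in[X,2X]$ such that
\[
\sum_{n\le N}\Big(\frac{-8d}{n}\Big)>0\qquad\text{for all } 1\le N\le 8d-2 .
\]
By periodicity, every partial sum of each of these primitive characters is non-negative.
\end{theorem}

\begin{remark}
By \cite{BM}, $X^{1-\ee}$ cannot be replaced by a constant multiple of $X$. The theorem does not cover prime conductors, for which the mean value that we use is not available.
\end{remark}

We bias $d$ by a resonator, in the sense of \cite{Sres}, whose strength grows as the primes get smaller. We then mollify $S(N)$ at all scales at once, and show that the chances of a sign change at the various scales add up to less than $1$. Proving non-vanishing through such a numerical inequality is the strategy of \cite{CS}, whose twisted second moment is our main arithmetic input. The truncated exponentials follow Harper \cite{Har} and Radziwi\l\l\ and Soundararajan \cite{RS}. The use of Cauchy determinants in Section~\ref{sec:mid} is a form of the boson--fermion correspondence. For short sums we compare $S(N)$ with an Euler product and bound the remainder by moments, as Angelo and Xu \cite{AX1} did for logarithmic sums, and we use the saddle point method as in \cite{HT}.

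\subsection*{Notation} Throughout, $\chi=\chi_{-8d}$ and $q=8d$. The letters $c,C$ denote positive constants that may change from line to line, and $o(1)$ refers to $X\to\infty$. We write $e(x)=e^{2\pi ix}$, and $O^*(a)$ for a quantity of modulus at most $a$. The integral $\int_{(c)}$ is taken along $\Re s=c$ and includes the factor $1/2\pi i$.

\section{A biased choice of discriminant: Proof of Theorem \ref{thm:main}}

For $j\ge5$ let $b_j=10^7j^4$, and put
\[
\kappa(v)=\sum_{j\ge5}e^{-b_jv},\qquad
\hat\nu(z)=\prod_{j\ge5}\Big(1+\frac z{b_j}\Big)^{-1}=\exp\int_0^\infty\kappa(v)(e^{-zv}-1)\frac{dv}v .
\]
Thus $\kappa(v)\le(10^7v)^{-1/4}$, with $\kappa(v)\asymp v^{-1/4}$ for small $v$. The function $\hat\nu$ is the Laplace transform of a probability measure $\nu$ on $[0,\infty)$ with mean less than $4\cdot10^{-10}$. Set
\[
g=1+\int_0^1\kappa(v)\,dv,\qquad \ell=\frac{\log X}{2g},\qquad y=\frac{\ell}{\log\ell},\qquad v_n=\frac{\log n}{\ell}.
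\]
Let $\mathcal D$ be the set of odd squarefree $d\in[X,2X]$ with $\chi(p)=1$ for all odd $p\le y$. We write $\langle\cdot\rangle$ for the mean over $\mathcal D$ with weight $\Phi(d/X)$, where $\Phi\ge0$ is a fixed smooth bump function on $[1,2]$. A \emph{polynomial of degree $D$} is a sum $\sum_{v_n\le D}a_n\chi(n)/\sqrt n$ over $e^\ell$-smooth $n$, with $a_n\ll X^{o(1)}$.

Let $T=\exp\big(\hf\sum_{y<p\le e^\ell}\kappa(v_p)\chi(p)/\sqrt p\big)$, and let $G_i$ be the part of $\log T$ with $e^{-i-1}<v_p\le e^{-i}$. Put
\[
\wT=\prod_{i\ge18}\ \sum_{m\le 6\beta_i+e^{i/2}}\frac{G_i^m}{m!},\qquad \beta_i=\kappa(e^{-i-1})e^{(i+1)/2}.
\]
This is a polynomial with non-negative coefficients. Since $\sum_ie^{-be^{-i}}e^{-i/2}\le2.21/\sqrt b$, its degree is at most $6e\cdot2.21\sum_jb_j^{-1/2}+\sum_{i\ge18}e^{-i/2}<0.003$.

Fix a smooth probability density $\omega$ on $[0,1]$ whose Laplace transform satisfies $\hat\omega(z)\ll\exp(-|z|^{2/3})$ for $\Re z\ge0$. For $0<\ee\le10^{-10}$ put
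\begin{equation}\label{eq:A}
A(u)=\sum_n\frac{\chi(n)}{\ee\sqrt n}\,\omega\Big(\frac{u-v_n}\ee\Big),
\end{equation}
and let $R$ be $A(0.49)$ formed with $\ee=10^{-10}$. The function
\[
\Lambda(z)=\Big(\frac q\pi\Big)^{z/2\ell}\frac{\Gamma(\frac34+\frac z{2\ell})}{\Gamma(\frac34)}L\Big(\frac12+\frac z\ell,\chi\Big)
\]
is even, and we write $\Lambda=\Lambda(0)=L(\hf,\chi)$. We choose $d\in\mathcal D$ at random according to
\[
\E_XY=\langle Y\Lambda^2R^2\wT^2\rangle\big/\langle\Lambda^2R^2\wT^2\rangle,
\]
and $\PP_X$ denotes the corresponding probability. Our smooth model for $S(N)$ is
\[
\Theta(u)=\frac1{2\pi}\int_{-\ell}^{\ell}\Lambda(i\tau)e^{i\tau(u-g)}\,d\tau,
\]
which is real and symmetric about $u=g$. The theorem rests on three propositions.

\begin{proposition}\label{prop:approx}
For fixed $u_*>0$,
\[
\frac1{|\Lambda|}\max_{u_*\le v_N\le2g-u_*}\Big|\frac{\ell S(N)}{2\sqrt N}-\Theta(v_N)\Big|\to0\qquad\text{in probability.}
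\]
\end{proposition}

\begin{proposition}\label{prop:mid}
For every $u_*>0$ there is $\eta>0$ such that, for large $X$, with probability at least $0.01$ we have $|\Theta(u)|\ge\eta|\Lambda|$ for all $u\in[u_*,g]$.
\end{proposition}

\begin{proposition}\label{prop:ends}
If $u_*>0$ is small enough and $X$ is large, then with probability at least $0.999$ we have $S(N)>0$ for all $1\le N\le q/2$ with $\min(N,q/N)\le e^{2u_*\ell}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $u_*$ as in Proposition \ref{prop:ends}. With probability at least $0.008$ its conclusion holds, and also, by Propositions \ref{prop:approx} and \ref{prop:mid}, $S(N)$ has constant sign for $u_*\le v_N\le2g-u_*$. The two ranges overlap and cover $[1,q/2]$, so $S(N)>0$ there. As $\chi$ is odd, $S(q-1-N)=S(N)$. The count follows from \eqref{eq:holder} below.
\end{proof}

The rest of this section collects the mean values that we need.

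\subsection{The random model}
Let $f$ be completely multiplicative, with $f(2)=0$ and $f(p)=1$ for odd $p\le y$. For $p>y$ let the $f(p)$ be independent, equal to $0$ with probability $1/(p+1)$ and otherwise to $\pm1$ with equal probability. Under the symbol $\E$, the character $\chi$ is always replaced by $f$. Put
\[
F(z)=\prod_{p\le e^\ell}\big(1-f(p)p^{-1/2-z/\ell}\big)^{-1},\qquad \Z_k=\E F(0)^kT^2,\qquad \E_kY=\frac{\E\,YF(0)^kT^2}{\Z_k}.
\]
For $\Re z>0$, let $\LL(z)$ be the same product over all primes. The $f(p)$ remain independent under $\E_k$.

\begin{lemma}\label{lem:CS}
Let $P$ have degree at most a fixed number less than $2$. For $|\Re z|,|\Re z'|\le10$ and $|z|,|z'|\le2\ell$,
\begin{equation}\label{eq:CS}
\langle\Lambda(z)\Lambda(z')P\rangle=\sum_{\pm,\pm}\gamma(\pm z,\pm z')\,\E\,F(\pm z)F(\pm z')P+O(X^{-c}).
\end{equation}
Here $\gamma$ is independent of $P$, and $\gamma\ll1$ when $|z|,|z'|,|z+z'|\ge1$. For bounded $z,z'$ we have $\gamma(z,z')\sim e^{g(z+z')}\xi(2z)\xi(2z')\xi(z+z')$, where $\xi$ is the meromorphic continuation of $\exp\int_1^\infty e^{-zv}dv/v$.
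\end{lemma}

\begin{proof}
Detect $\mathcal D$ by $\prod_{2<p\le y}\hf(\chi(p)+\chi(p)^2)$. This changes lengths and coefficients by factors $X^{o(1)}$, so the twist has length $N\le X^{1-c}$. As in \cite[Section 2]{CS}, write $\mu^2(d)=\sum_{a^2\mid d}\mu(a)$ and split at $a=Z$, a small power of $X$. By Cauchy's inequality, Heath-Brown's large sieve and his fourth moment bound \cite{HB}, the terms $a>Z$ contribute $\ll X^{o(1)}(1/Z+\sqrt{N/X})$.

The terms $a\le Z$ are evaluated in \cite[Proposition 2.3]{CS}, with a total error
\[
\ll X^{o(1)}\big(1/Z+(N/X)^{1/4}+Z\sqrt{N/X}\big).
\]
Comparing Euler factors shows that its four main terms are those of \eqref{eq:CS}. The factor $\gamma$ is the product of the mean of $(q/\pi)^{(z+z')/2\ell}$, the gamma factors, and the continuation of $\E[\LL(z)\LL(z')/F(z)F(z')]$. The last of these is $1+o(1)$ times the product of $\prod_{p>e^\ell}(1-p^{-1-w/\ell})^{-1}$ over $w=2z,2z',z+z'$. The prime number theorem gives the assertions about $\gamma$.
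\end{proof}

Apply the maximum principle on circles about $\pm i\tau$ that keep away from the poles of $\gamma$. For $|\tau|\le\ell$ and $P$ of degree at most $0.999$, this gives
\begin{equation}\label{eq:upper}
\langle|\Lambda(i\tau)P|^2\rangle\ll\max_{|z\pm i\tau|\le10}\E|F(z)P|^2+X^{-c}.
\end{equation}

Let $F_p,T_p$ be the factors of $F,T$ at $p>y$, and let $h(v)=\sum_ik_ie^{-z_iv}$ with $k_i$ and $\Re z_i$ bounded. Expanding in powers of $p^{-1/2}$,
\begin{equation}\label{eq:local}
\E\,T_p^2\prod_iF_p(z_i)^{k_i}=\exp\Big(\frac{(h(v_p)+\kappa(v_p))^2+h(2v_p)}{2p}+O\Big(\frac\ell{p^2\log p}\Big)\Big).
\end{equation}
The errors add up to $o(1)$. In particular $\Z_k\gg1$ for $k\ge0$, and $\Z_2\Z_6\ll\ell^C\Z_4^2$.

\begin{lemma}\label{lem:euler}
Fix $k$ and $r\ge1$, and take $L^r$ norms with respect to $\E_k$. Let $|\Re z|\le20$, $\tau=\Im z$ and $Q=F(z)/F(0)$. Then
\[
\|Q^{\pm1}\|_r\ll e^{|\tau|^{0.6}},\qquad \limsup_{X\to\infty}\|Q^{\pm1}\|_r\ll|\hat\nu(i\tau)|^{\pm1}(2+|\tau|)^{C},
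\]
and $\|Q\|_r\ll e^{-c|\tau|^{1/4}}$ if $|\tau|\le2\ell$. The same holds for $\LL(z)/F(0)$ if $\Re z\ge1$.
\end{lemma}

\begin{proof}
By \eqref{eq:local},
\[
\log\|Q^{\pm1}\|_r=\mp\Sigma\mp\sum_{y<p\le e^\ell}\kappa(v_p)\frac{1-\cos\tau v_p}{p}+O(\log(2+|\tau|)),
\]
where $\Sigma\asymp\sum_{2<p\le y}(1-\cos\tau v_p)/\sqrt p$. The first two bounds follow. For the last, use the primes with $1\le|\tau|v_p\le2$ if $|\tau|\le\ell/\log y$. Otherwise use the primes in $(y/2,y]$, which give $\Sigma\gg\sqrt y/\log^3y$. The primes above $e^\ell$ contribute a bounded factor.
\end{proof}

\subsection{Removing the truncation}
Given the set of primes at which $f$ vanishes, a polynomial is multilinear in the remaining signs $f(p)$. In the next lemma, degrees refer to this form.

\begin{lemma}\label{lem:trunc}
Take $L^2$ norms with respect to $\E_2$. Suppose that $P$ has degree at most $4$, and degree at most $1+3e^{-i}$ in the variables of $G_i$ for each $i\ge18$. Then $\|P(\wT/T-1)\|\le10^{-30}\|P\|$ for large $X$. Moreover $\wT/T$ has bounded moments of every fixed order under each $\E_k$.
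\end{lemma}

\begin{proof}
Condition on the zeros of $f$. The signs then have means $m_p\sim(2+\kappa(v_p))/\sqrt p$. In the orthonormal basis of functions of $f(p)$ whose first element is $1$, multiplication by $f(p)$ has diagonal entries $\pm m_p$ and off-diagonal entries at most $1$. Let $G=\sum g_pf(p)/\sqrt p$ be a real sum over primes with $v_p\le v$, and let $P$ have degree $D$ in these primes. In the product basis, Cauchy's inequality with weights $v_p$ shows that the part of $G$ that lowers degrees has norm at most $(D\sum g_p^2/pv_p)^{1/2}$. The part that raises degrees is its adjoint. Hence
\begin{equation}\label{eq:op}
\|GP\|\le\Big(2\Big((D+v)\sum_p\frac{g_p^2}{pv_p}\Big)^{1/2}+\sum_p\frac{|g_p|m_p}{\sqrt p}\Big)\|P\|.
\end{equation}
For $i\ge18$ this gives $\|G_i^mP\|\le\big(0.81\beta_i\sqrt{1+(m+3)e^{-i}}\big)^m\|P\|$. Now
\[
\Big|e^{-G}\sum_{m\le n}\frac{G^m}{m!}-1\Big|\le\sum_{m>n}\frac{(2|G|)^m}{m!},
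\]
and $2^m\|G_i^mP\|/m!\le0.8^m\|P\|$ for $m>6\beta_i+e^{i/2}$. For the sum $G$ over the omitted primes $v_p>e^{-18}$ we take $n=0$. Here $\kappa\le10^{-41}$, so the constant in \eqref{eq:op} is at most $10^{-36}\sqrt{D+1}$.

These estimates hold conditionally on the other blocks. Expanding the product over the blocks therefore gives the first claim. The second follows from the same series, since the $L^m$ norm of $G_i$ is $\ll\kappa\sqrt m+\kappa^2$ with $\kappa=\kappa(e^{-i-1})$, and $\kappa^2/\beta_i\to0$.
\end{proof}

Since $R=\int_{(1)}\LL(x)e^{0.49x}\hat\omega(10^{-10}x)dx$ in the model, $R/F(0)$ has bounded moments. Lemma \ref{lem:gram} below, which uses only the results above, shows that $\langle\Lambda^2R^2\wT^2\rangle\asymp\Z_4$. So \eqref{eq:upper} and H\"older's inequality give
\begin{gather}
\E_X|P|^2\ll(\E_4|P|^4)^{1/2}+X^{-c}\qquad(\deg P\le\hf),\label{eq:transfer}\\
\E_X\Big|\frac{\Lambda(i\tau)}\Lambda\Big|\ll e^{-c|\tau|^{1/4}}\quad(|\tau|\le\ell),\qquad \limsup_{X\to\infty}\E_X\Big|\frac{\Lambda(i\tau)}\Lambda\Big|\ll|\hat\nu(i\tau)|(2+|\tau|)^C.\label{eq:decay}
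\end{gather}
By \cite{HB}, each of $\langle\Lambda^4\rangle$, $\langle R^8\rangle$, $\langle\wT^{16}\rangle$ is at most $X^{o(1)}$. Hence, for any $\mathcal B\subset\mathcal D$,
\begin{equation}\label{eq:holder}
\PP_X(\mathcal B)\le X^{o(1)}(|\mathcal B|/X)^{1/8},\qquad \E_X\Lambda^{-2}\le X^{o(1)}.
\end{equation}

\section{High frequencies: Proof of Proposition \ref{prop:approx}}

A sharp cutoff involves $L(\hf+it,\chi)$ for $t$ as large as $\sqrt X$. The primes up to $y$ make these values much smaller than $\Lambda$. Put $\zeta_y(s)=\prod_{2<p\le y}(1-p^{-s})^{-1}$.

\begin{lemma}\label{lem:zy}
For fixed $B$ and $\hf\le\alpha\le0.91$, we have $\int_{1/2}^X|\zeta_y(\alpha+it)/\zeta_y(\alpha)|\,dt/t\ll\ell^{-B}$.
\end{lemma}

\begin{proof}
The ratio is at most $1$. It is at most $\exp(-y^{0.08})$ unless the mean of $p^{it}$ over $y/2<p\le y$ has modulus at least $1-c$. Fix an integer $r$. By the prime number theorem with the Vinogradov--Korobov error term, this exception does not occur for $\hf\le t\le y^r$. For $H\ge y^r$, the $2r$-th moment shows that it occurs on a proportion $\ll(\log y/y)^r$ of $[H,2H]$.
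\end{proof}

\begin{lemma}\label{lem:high}
For fixed $B$, we have $\int_1^{\sqrt X}\E_X|L(\hf+it,\chi)/\Lambda|\,dt/t\ll\ell^{-B}$.
\end{lemma}

\begin{proof}
By \eqref{eq:upper}, $\langle\Lambda^2R^4\wT^2\rangle\ll\Z_6$. By Cauchy's inequality it is therefore enough to show, for every $B$ and $1\le H\le\sqrt X$, that the mean of $\langle|L(\hf+it,\chi)|^2\wT^2\rangle$ over $t\in[H,2H]$ is $\ll\ell^{-B}\Z_2$. The functional equation gives $|L(\hf+it,\chi)|\le2|I|$, where
\[
I=\int_{(3)}\sum_n\frac{(\frac{-8d}n)}{n^{1/2+it+s}}\Big(\frac{8d}\pi\Big)^{s/2}\frac{\Gamma(\frac34+\frac{it+s}2)}{\Gamma(\frac34+\frac{it}2)}X^{s^2/20}\frac{ds}s .
\]
Write $\wT^2\prod_{2<p\le y}\hf(\chi(p)+\chi(p)^2)=\sum_lc_l(\frac{-8d}l)$. This is non-negative, and $\sum|c_l|l^2\ll X^{0.008}$. We may thus sum over all odd $d$, and apply Poisson summation in the form \cite[Lemma 3.6]{CS}, with dual variable $k$.

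The term $k=0$ is the corresponding mean in the random model, except that $f(p)=0$ now has probability $1/p$. This does not affect \eqref{eq:local}. Move to $\Re s=1/\ell$, where the part $|\Im s|>\hf$ is negligible. By \eqref{eq:local} and Lemma \ref{lem:trunc},
\[
\E|\LL(1+i\ell t')\wT|^2\ll\ell^C\Z_2\,\big|\zeta_y(\hf+\tfrac1\ell+it')/\zeta_y(\hf)\big|^2 .
\]
So this term is acceptable by Lemma \ref{lem:zy}.

For $k\ne0$, let $s,s'$ be the variables in $I$ and $\bar I$. Separate variables in the Fourier transform by Mellin inversion, with a variable $w$ on a line $\Re w>0$. The Gauss sums are evaluated in \cite[Lemma 3.3]{CS}. With $\psi=(\frac{-4k}\cdot)$, the sum over the two variables $n$ becomes
\[
L(1+it+s-w,\psi)\,L(1-it+s'-w,\psi)\,Z .
\]
Here $Z$ is holomorphic and $\ll l^{\Re w}|kl|^\delta$ when both arguments have real part at least $\hf+\delta$, for a small fixed $\delta$. Apart from $X^{o(1)}$ and factors that decay rapidly in the imaginary directions, this is multiplied by
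\[
c_l\,(XH)^{\Re(s+s')/2}\,(X|k|)^{-\Re w}\,X^{\Re(s^2+s'^2)/20}.
\]
Move to $\Re s=\Re s'=\Re w-\hf+\delta$. We use the standard bound $\ll(1+\sqrt{|k|/H})|kH|^\delta$ for the mean square of $L(\hf+\delta+it,\psi)$ over $|t|\ll H$.

If $-k$ is not a square there are no poles. Take $\Re w=1$ for $|k|\le H$, and $\Re w=2$ for $|k|>H$. The total is $\ll X^{-1/2+0.225+0.008+O(\delta)}H^{1/2}\ll X^{-c}$.

If $-k$ is a square, take $\Re w=0.6$, so that the sum over $k$ converges. The integral on the new lines and the two single residues are $\ll X^{-1/4+0.03}H^{0.35}\ll X^{-c}$. At the double residue $s=w-it$, $s'=w+it$, we have $\Re(s^2+s'^2)\le0.72-2t^2$. Since $t\ge1$, this term is also $\ll X^{-c}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Perron's formula at height $\sqrt X$ and the convexity bound give, in the stated range,
\[
\frac{S(N)}{\sqrt N}=\frac1{2\pi}\int_{-\sqrt X}^{\sqrt X}L(\hf+it,\chi)\frac{N^{it}}{\hf+it}\,dt+O(X^{-c}).
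\]
For $|\tau|\le\ell$ we have $L(\hf+i\tau/\ell,\chi)=\Lambda(i\tau)e^{-ig\tau}(1+O(|\tau|/\ell))$. So the difference in the proposition is
\[
\ll\frac1\ell\int_0^\ell\tau|\Lambda(i\tau)|\,d\tau+\ell\int_1^{\sqrt X}|L(\hf+it,\chi)|\frac{dt}t+X^{-c}.
\]
Now use \eqref{eq:decay}, Lemma \ref{lem:high} and \eqref{eq:holder}.
\end{proof}

We also need a version for smooth sums. For $k\ge4$ define the polynomial
\[
A_k(u)=\int_{(1)}L\Big(\frac12+\frac s\ell,\chi\Big)\prod_{j>k}\Big(1+\frac s{b_j}\Big)e^{us}\hat\omega(\ee s)\,ds
\]
of degree $u$, and put $A_\infty=A$. Then
\begin{equation}\label{eq:ode}
A_{k-1}=A_k+A_k'/b_k .
\end{equation}
Move the line to $\Re s=0$ and argue as above. We find that $\limsup_X\E_X\sup_u|A_K(u)-\Theta(u)|/|\Lambda|$ is
\begin{equation}\label{eq:AK}
\ll\int_{\mathbb R}(2+|\tau|)^C|\hat\nu(i\tau)|\,\Big|\hat\omega(i\ee\tau)\prod_{j>K}\Big(1+\frac{i\tau}{b_j}\Big)-1\Big|\,d\tau .
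\end{equation}
By dominated convergence this tends to $0$ as $K\to\infty$ and $\ee\to0$, and the case $K=\infty$ is included.

\section{The middle range: Proof of Proposition \ref{prop:mid}}\label{sec:mid}

Proposition \ref{prop:mid} follows from \eqref{eq:AK} and the next two lemmas, because $0.406+0.578<0.99$.

\begin{lemma}\label{lem:long}
There is $\eta>0$ such that, for large $X$, outside an event of probability $0.406$ we have $|R|\ge\eta|\Lambda|$, and $|\Theta(u)|\ge\eta|\Lambda|$ for all $u\in[\frac14,g]$.
\end{lemma}

\begin{lemma}\label{lem:short}
For every $u_*>0$ there is $\eta>0$ with the following property. If $K$ is large, $\ee$ is small in terms of $K$, and $X$ is large in terms of both, then outside an event of probability $0.578$ we have $|A_K(u)|\ge\eta|R|$ for all $u\in[u_*,\frac14]$.
\end{lemma}

\subsection{Mean squares as Gram determinants}
Put $L^\circ(z)=L(\hf+z/\ell,\chi)/\hat\nu(z)$. We consider
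\begin{equation}\label{eq:P}
P=\int_{(1)}\int_{(2)}\int_{(3)}W(x,s,\sigma)\frac{L^\circ(x)L^\circ(s)}{L^\circ(\sigma)}\,d\sigma\,ds\,dx+\int_{(1)}W_1(x)L^\circ(x)\,dx,
\end{equation}
where the Dirichlet series are integrated term by term. We assume that $W,W_1$ commute with complex conjugation. We also assume that they stay holomorphic when all lines are moved right by the same amount $a\ge0$, and that they are then $\ll e^{Da}\exp(-c(|x|+|s|+|\sigma|)^{2/3})$ and $\ll e^{Da}\exp(-c|x|^{2/3})$ respectively. Then $P$ is a real polynomial of degree $D$.

For functions $g_i$ on $\mathbb R$, let $g_1\wedge\dots\wedge g_n$ be the function $\det(g_i(w_j))$. We give it the norm whose square is the Gram determinant of the $g_i$ in $L^2[0,1]$. Write $J(w)=1-w$, $e_x(w)=e^{-xw}$ and
\[
\rho(x,s,\sigma)=\frac{\sigma^2(s^2-\sigma^2)(x^2-\sigma^2)}{s^3x^3(s^2-x^2)},\qquad
\Omega_r=\int_{(1)}\int_{(2)}\int_{(3)}W\rho\,e^{-\sigma r}J\wedge e_x\wedge e_s .
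\]
We attach to $P$ the vector
\[
\vv(P)=\Big((\Omega_r)_{r\ge0},\ \int_0^\infty\Omega_r(-r,\cdot,\cdot)\,dr+\int_{(1)}\frac{2W_1(x)}{x^3}J\wedge e_x\,dx\Big)=(\Omega,\Omega'),
\]
with $|\vv(P)|^2=\int_0^\infty\|\Omega_r\|^2dr+\|\Omega'\|^2$.

\begin{lemma}\label{lem:gram}
There is a constant $c_0>0$ such that, writing $[Y]=\langle Y\wT^2\rangle/(c_0\Z_4)$, every fixed $P$ as above with $D\le0.996$ satisfies
\[
[\Lambda^2P^2]=(1+O^*(10^{-9}))\,|\vv(P)|^2+o(1).
\]
\end{lemma}

\begin{proof}
We first evaluate the main term of \eqref{eq:CS} with $T$ in place of $\wT$. Suppose that $\Re z,\Re z'>0$. In the model we may use the complete products $\LL$ in \eqref{eq:P}, and Lemma \ref{lem:euler} justifies passing to the limit under the integrals. Extending $T$ to all primes only introduces a factor independent of $P$. By \eqref{eq:local} and Frullani's integral, for a suitable $c_0$,
\begin{multline}\label{eq:ratio}
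\frac1{c_0\Z_4}\E\,T^2\LL(z)\LL(z')\frac{L^\circ(x)L^\circ(s)L^\circ(x')L^\circ(s')}{L^\circ(\sigma)L^\circ(\sigma')}\\
\longrightarrow\frac{\hat\nu_1(z)\hat\nu_1(z')}4\cdot\frac{\prod_a(a+\sigma)(a+\sigma')}{(\sigma+\sigma')\prod_aa\prod_{\{a,a'\}}(a+a')}.
\end{multline}
Here $a$ runs over $z,z',x,s,x',s'$, the last product is over pairs of distinct variables, and $\hat\nu_1(z)=\exp\int_0^1\kappa(v)(e^{-zv}-1)dv/v$. By Vitali's theorem, the resulting formula for each term of \eqref{eq:CS} continues to a neighbourhood of $z=z'=0$.

Let $\Xi$ be holomorphic and symmetric, with cubic terms $a(z^3+z'^3)+bzz'(z+z')$. Then $\sum_{\pm,\pm}\Xi(z,z')/(4zz'(z+z'))$, where the signs act on $z$ and $z'$, takes the value $b-a$ at the origin. By the choice of $g$, we have $e^{gz}\hat\nu_1(z)=\exp(z+c_2z^2-c_3z^3/3+\cdots)$, with $0<c_3<10^{-27}$.

Put $(\xi_i)=(x,s,-\sigma')$, $(\xi_i')=(x',s',-\sigma)$, $p_j=\sum\xi_i^{-j}+\sum\xi_i'^{-j}$ and $\Delta=\det(1/(\xi_i+\xi_j'))$. Cauchy's determinant formula shows that the sum of the four terms at $z=z'=0$ is
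\begin{equation}\label{eq:kernel}
-\rho\rho'\Delta\cdot\tfrac13\big((1-p_1)^3+p_3+c_3\big),\qquad \rho'=\rho(x',s',\sigma').
\end{equation}

Now adjoin $\xi_0=z$ and $\xi_0'=z'$ to the determinant. Multiply the new row by $e^z$ and the new column by $e^{z'}$, and extract the coefficient of $zz'$ from the part of total degree $2$. The new entries become $1/\xi-1/\xi^2$, with $1/3$ in the corner. By Cauchy's formula again, the new determinant is $\frac13((1-p_1)^3+p_3)\Delta$.

Its upper $3\times3$ block consists of the inner products of $J,e_x,e_s$ with $J,e_{x'},e_{s'}$. These are taken over $[0,\infty)$, except that $J$ is paired with itself over $[0,1]$. Its last column consists of the numbers $-\int_0^\infty g_i(-r)e^{-\sigma r}dr$ for $g_i=J,e_x,e_s$, and similarly for its last row. The last entry is $-\int_0^\infty e^{-(\sigma+\sigma')r}dr$. Expanding along the last row and column therefore writes \eqref{eq:kernel}, without $c_3$, as the inner product that defines $\vv$. The integral with $W_1$ is the limiting case $s=\sigma$.

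Moving the lines to the right shows that $\iiint W\rho\,e^{-xw_1-sw_2-\sigma r}$ vanishes for $w_1+w_2+r>D$. So after integration all inner products may be taken over $[0,1]$, and we obtain $|\vv(P)|^2+c_3Q/3$. Here $Q$ is the analogue of $|\vv(P)|^2$ with $J$ omitted, and it corresponds to the kernel $-\rho\rho'\Delta$. Looking at the part where one variable lies in $[D,1]$, we see that $|\vv(P)|^2\ge(1-D)^3Q/3\ge2\cdot10^{-8}Q$.

It remains to restore $\wT$. By the formula $b-a$, the main term of $[\Lambda^2P^2]$ is $\lambda\,\E_2[P^2\,\mathcal C\,\wT^2/T^2]$, where $\lambda$ is independent of $P$ and $\lambda\,\E_2P^2\to Q$. The factor $\mathcal C$ is a polynomial of weighted degree $3$ in the derivatives
\[
(\log F)^{(j)}(0)=\pm\sum_{y<p\le e^\ell}v_p^jf(p)/\sqrt p+O^*(2)\qquad(j\le3),
\]
and the sum of the moduli of its coefficients is less than $500$. By \eqref{eq:op}, each of these sums over primes multiplies norms by at most $7$. So Cauchy's inequality and Lemma \ref{lem:trunc} bound the effect of the truncation by $10^{-23}Q+o(1)$.
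\end{proof}

For example, $\vv(A(u))=(0,J\wedge\psi_u)$, where $\psi_u(w)$ is the mean of $(u-w-Y)_+^2$ and $Y\ge0$ has Laplace transform $\hat\nu(z)\hat\omega(\ee z)$. For $0\le w\le1$, replacing $Y$ by $0$ changes $\psi_u$ and $\partial_u\psi_u$ by at most $10^{-9}$. This is absorbed by the rounding below. We have
\begin{equation}\label{eq:V}
\|J\wedge(u-w)_+^2\|^2=\frac{u^5(48-5u(4-u)^2)}{720}.
\end{equation}
In particular $|\vv(R)|^2>0.000698$ and $|\vv(A(0.996))|>0.0645$. We shall repeatedly use $\E_X(P/R)^2\le[\Lambda^2P^2]/[\Lambda^2R^2]$.

\subsection{Long sums}
Lemma \ref{lem:gram} does not reach the point $u=g$. To get there, we put $\Theta$ in the place of $\Lambda$.

\begin{lemma}\label{lem:first}
Let $P=\int_0^{0.996}A(v)\,dm(v)$, where $m\ge0$ is a finite measure. For $0\le u\le g$,
\[
[\Theta(u)^2P^2]\le\frac g{20}\Big(\int v^{5/2}dm\Big)^2+o(1),\qquad[\Theta'(u)^2P^2]\le\frac1{24}\Big(\int v^2dm\Big)^2+o(1).
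\]
Moreover $[(\Lambda-2\int_0^g\Theta)^2P^2]=o(1)$.
\end{lemma}

\begin{proof}
For $l\le X$, let $l_1$ be the product of the primes $p>y$ that divide $l$ to an odd power. Our choice of $y$ gives $\sum_{p\mid l,\,p>y}1/p=o(1)$. Hence, for bounded $z,z'$, replacing $1$ by $f(l)$ multiplies $\E F(z)F(z')$ by $l_1^{-1/2}\sum_{ab=l_1}e^{-zv_a-z'v_b}(1+o(1))$.

The polynomial $P^2\wT^2$ has non-negative coefficients. So along a subsequence,
\[
[\Lambda(z)\Lambda(z')P^2]\to\int\sum_{\pm,\pm}\frac{e^{z(g-x)+z'(g-x')}}{zz'(z+z')}\,d\mu(x,x'),
\]
where $\mu\ge0$ is symmetric and supported in $x,x'\ge0$, $x+x'<2$. Also $\mu\le\mu_1$, where $\mu_1$ is the corresponding limit with $T$ in place of $\wT$.

The Laplace transform of $\mu_1$ is computed as in \eqref{eq:ratio}. For the product $L^\circ(s)L^\circ(s')$ it is
\[
\frac{\hat\nu_1(z)\hat\nu_1(z')}{ss'(s+s')(s+z)(s+z')(s'+z)(s'+z')}.
\]
Let $\lambda_t$ be Lebesgue measure on the triangle $x,x'\ge0$, $x+x'\le t$. Then $\mu_1$ is the integral against $dm(v)\,dm(v')$ of averages of translates of the measures $\int_0^\infty\lambda_{v_1-t}*\lambda_{v_1'-t}\,dt$, with $v_1\le v$ and $v_1'\le v'$. By Cauchy's inequality, such a measure has mass at most $(vv')^{5/2}/20$, and under it $x-x'$ has density at most $(vv')^2/24$.

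Put $a=g-x$ and $a'=g-x'$. Up to a term that is odd under $x\leftrightarrow x'$, the sum over signs equals
\[
\int_0^{(a+a')/2}\frac{2\sinh z(a-w)}z\cdot\frac{2\sinh z'(a'-w)}{z'}\,dw .
\]
The bounds \eqref{eq:upper} and Lemma \ref{lem:euler} allow us to integrate over $z=i\tau$ and $z'=i\tau'$. This gives
\[
[\Theta(u)\Theta(u')P^2]\to\iint_{0}^{(a+a')/2}\theta_u(a-w)\theta_{u'}(a'-w)\,dw\,d\mu,\qquad\theta_u(t)=\operatorname{sgn}(t)1_{|g-u|<|t|}.
\]
The first and last assertions follow, since $|a-w|,|a'-w|\le g$. The numbers $a-w$ and $a'-w$ are never both negative. So an increment of $\Theta$ over an interval of length $h$ in $[0,g]$ has limiting mean square at most $\int(h-|x-x'|)_+\,d\mu_1$. Letting $h\to0$ gives the second assertion; the rapid decay in $\tau$ makes this limit uniform in $X$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:long}]
By direct integration, the unit vector in the direction of $J\wedge(u-w)_+^2$ moves with speed
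\[
\frac{8\sqrt5\,(1-u)\sqrt{3-2u}}{u\,(48-5u(4-u)^2)} .
\]
The integral of this function is $0.4803\ldots$ over $[0.25,0.49]$, and $0.4292\ldots$ over $[0.49,1]$.

Let $P_t$, $0\le t\le\vartheta$, be a path of unit vectors parametrized by arc length. The path $P_t\cos\vartheta/\cos(\vartheta-t)$ also starts at $P_0$, and its length is $\sin\vartheta$. We apply this on each side of $u=0.49$. It gives a positive function $c(u)$, bounded above and below independently of $\ee$, such that $Y(u)=c(u)A(u)/R-1$ satisfies
\[
\E_X\sup_{[0.25,\,0.49]}Y^2\le\sin^2(0.481),\qquad\E_X\sup_{[0.49,\,0.996]}Y^2\le\sin^2(0.43).
\]
Moreover $c(0.996)\le|\vv(R)|/0.0645$.

Let $B=2\int_0^{0.996}A(v)\,dv$ and $\Delta=\int_{0.996}^g|\Theta'(u)|\,du$. Lemma \ref{lem:first} with $P=R$ gives $\E_X(\Theta(u)/\Lambda)^2\le2.03$. With its last assertion and \eqref{eq:AK}, this shows that for small $\ee$ we have $|\Lambda|\le2|B|$ outside an event of probability $16\cdot2.03\cdot0.004^2+10^{-5}<0.0006$. Lemma \ref{lem:first} with $P=B$ gives
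\[
\Big(\E_X\,1_{|\Lambda|\le2|B|}\big(c(0.996)\Delta/R\big)^2\Big)^{1/2}\le\frac{2\cdot0.00401}{0.0645}\cdot\frac2{3\sqrt{24}}<0.017 .
\]
We now apply Chebyshev's inequality. Outside an event of probability
\[
0.999^{-2}\big(\sin^2(0.481)+(\sin0.43+0.017)^2\big)+0.0006<0.405,
\]
we have $|\Lambda|\le2|B|$, $|Y|\le0.999$ on $[0.25,0.996]$, and $|Y(0.996)|+c(0.996)\Delta/|R|\le0.999$.

Since $\E_X(B/R)^2\ll1$, we also have $|\Lambda|\ll|R|$ outside a further event of probability $0.0005$. Finally, take $\ee$ small and use \eqref{eq:AK} to replace $A$ by $\Theta$.
\end{proof}

\subsection{Mollifying the shorter sums}
Put $u_4=\frac14$ and $u_k=1/(10b_k)$ for $k\ge5$. We mollify $A_k$ on $I_k=[u_{k+1},u_k]$.

Let $B_k=k!A_k/(b_5\cdots b_k)$, and let $N=N_k$ be the function on $[0,\infty)$ with Laplace transform $k!\,s^{-5}\prod_{5\le j\le k}(s+b_j)^{-1}$. Thus $N_k=\mathcal K_kw^k$, where $\mathcal K_k$ is the convolution operator with symbol $\prod_{5\le j\le k}s/(s+b_j)$. This operator is a contraction on $L^2[0,u]$ for every $u$.

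Write $\vv(R)=(0,J\wedge\psi)$, where $\psi(w)=\int_{(1)}\hat\psi(x)e^{-xw}dx$. For $j\ge4$ let
\[
\phi(r)=\frac{(u-r)_+^j}{(k+j)u^{k+j-1}}=\int_{(3)}\hat\phi(\sigma)e^{-\sigma r}d\sigma,
\]
and define the mollifier
\[
M_{k,j}(u)=\int_{(1)}\int_{(3)}\frac{x^3\hat\psi(x)\hat\phi(\sigma)\hat\omega(\ee\sigma)}{\sigma^2(\sigma^2-x^2)}\,\frac{L^\circ(x)}{L^\circ(\sigma)}\,d\sigma\,dx .
\]
It depends on $k$ only through a positive constant. The product $B_k(u)M_{k,j}(u)$ has the form \eqref{eq:P}, with degree $0.49+2u\le0.99$.

As $\ee\to0$, its vector and the $u$-derivative of its vector converge, uniformly on $I_k$, to those obtained by omitting the factors $\hat\omega(\ee\,\cdot)$. We compute with these limits. We have
\[
W\rho=\hat\psi(x)\hat\phi(\sigma)e^{us}\hat N(s)(\sigma^2-s^2)\frac{s^2}{s^2-x^2},\qquad
\frac{s^2}{s^2-x^2}=1+\frac{x^2}2\iint_{|a|\le t}e^{-st-xa}\,da\,dt .
\]
Therefore
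\begin{equation}\label{eq:Omega}
\Omega_r=J\wedge\psi\wedge E(\cdot,r)+\frac12\iint_{|a|\le t}J\wedge\psi''(\cdot+a)\wedge E(\cdot+t,r)\,da\,dt,
\end{equation}
where
\[
E(w,r)=N(u-w)\phi''(r)-N''(u-w)\phi(r).
\]
Integration by parts gives
\[
\int_0^\infty E(t-r,r)\,dr=m(t):=N'(u-t)\phi(0)-N(u-t)\phi'(0).
\]
So the second component of $\vv(B_kM_{k,j})$ contains the main term $m(0)J\wedge\psi$.

If $N=w^k$ then $m(0)=1$. In general, write $N'$ and $N$ as convolutions of exponentials and apply Jensen's inequality on the simplex. For $u\le u_k$ this gives
\begin{equation}\label{eq:m}
m(0)\ge1-\frac uk\sum_{5\le i\le k}b_i\ge0.96 .
\end{equation}

Let $E_{k,j}$ denote $E$ with $N$ replaced by $w^k$. Then $E=\mathcal K_kE_{k,j}$, with $\mathcal K_k$ acting on the variable $u-w$. In $L^2([0,u]^2)$ the following norms do not depend on $u$, and integrating monomials gives
\begin{align*}
\|E_{k,k}\|^2&=\frac{2(k-1)^2}{(2k-3)(2k-1)^2(2k+1)}\le\frac2{15k^2},\\
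\|u\partial_uE_{k,k}\|^2&=\frac{8k^2-16k-1}{4(2k-5)(2k-3)(2k-1)(2k+1)}\le\frac4{15k^2},\\
\|E_{k,k+1}\|^2=\|E_{k+1,k}\|^2&=\frac{k^2(24k^2-16k-28)}{(4k^2-9)(4k^2-1)(2k+1)^2}\le\frac3{2(2k+1)^2}.
\end{align*}
The inner product of $E_{k,k+1}$ and $E_{k+1,k}$ is $-1/(2(2k+1)^2)$. For $k=4$ the first two quantities are $2/245$ and $1/60$.

\begin{lemma}\label{lem:error}
Let $\mathbf e(u)=\vv(B_kM_{k,k}-m(0)R)/|\vv(R)|$. For $u\in I_k$ we have
\[
|\mathbf e(u)|\le\Gamma(u)\|E_{k,k}\|,\qquad|u\,\mathbf e'(u)|\le\Gamma(u)\|u\partial_uE_{k,k}\|,
\]
where $\Gamma=1+10^{-8}$ if $k\ge5$, and if $k=4$,
\[
\Gamma(u)=(1+12u+61u^2+167u^3+210u^4+96u^5)^{1/2}+21u^2 .
\]
\end{lemma}

\begin{proof}
Consider a term $J\wedge h\wedge E(\cdot+t,r)$ of \eqref{eq:Omega}. It contributes $m(t)J\wedge h$ to the second component. Its remaining contribution to $\vv$ is
\[
\Big(J\wedge h\wedge E(\cdot+t,r),\ \int_0^u\big(J(-r)h-h(-r)J\big)\wedge E(\cdot+t,r)\,dr\Big).
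\]
This vanishes for $t>u$, and its squared norm is at most $\mathcal G(h)\|E\|^2$, where
\[
\mathcal G(h)=\|J\wedge h\|^2+\int_0^u\|J(-r)h-h(-r)J\|^2dr .
\]

For $h=\psi$, the component of $\psi$ orthogonal to $J$ has squared norm $0.0020968\ldots$. Its value at $-r$ is $0.13686\ldots+0.87676\ldots r+r^2$. Hence
\[
\frac{\mathcal G(\psi)}{|\vv(R)|^2}\le1+\int_0^u\Big(3(1+r)^2+\frac{(0.13687+0.87677r+r^2)^2}{0.0020968}\Big)dr,
\]
which is at most the polynomial in the statement.

For $|a|\le\frac14$, the function $\psi''(\cdot+a)$ is an average of functions $h=2\cdot1_{w\le b}$ with $b\le0.74$. On an interval $[1-L,1]$, the Gram determinant of $J$ and $h$ is $4L^4(x/3-x^2(1-x/2)^2)$, where $x$ is the proportion of the interval on which $h\ne0$. For $x\le0.792$ this is at most $0.144L^4$. Now $\mathcal G(h)$ is at most the Gram determinant on $[-\frac14,1]$. Taking $L=\frac54$ and $L=1$, we get
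\[
\mathcal G(h)^{1/2}\le22.5\,|\vv(R)|,\qquad\|J\wedge h\|\le14.4\,|\vv(R)| .
\]
Altogether,
\[
|\mathbf e(u)|\le\Big(\frac{\mathcal G(\psi)^{1/2}}{|\vv(R)|}+11.25u^2\Big)\|E\|+14.4\int_0^ut\,|m(t)|\,dt .
\]
The same bound holds for $u\,\mathbf e'(u)$, with $u\partial_u$ applied to $E$ and $m$. For $k=4$ the last integral is $u^2/24$, and $u^2/12$ for the derivative, which gives the constant $21$. For $k\ge5$ it is at most $2ku^2$ in both cases, since $\mathcal K_k$ is a contraction, and $u\le10^{-8}k^{-4}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:short}]
Let $Y_k(u)=B_kM_{k,k}/R-m(0)$. On an interval $[a,b]$ we have
\[
\sup Y^2\le\hf\big(Y(a)^2+Y(b)^2\big)+\int_a^b|YY'| .
\]
For $k=4$ we have $m(0)=1$ and $\log(u_4/u_5)<23.48$. The square root in $\Gamma$ is at most $1+9.5u$. This gives $\Gamma(\frac14)^2<22$ and $\int_0^{1/4}(\Gamma^2-1)\,du/u<9.83$. By Lemmas \ref{lem:gram} and \ref{lem:error},
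\[
\E_X\sup_{I_4}Y_4^2\le\frac{22+1.01}{245}+\frac{23.48+9.83}{\sqrt{7350}}<0.483 .
\]
For $k\ge5$ we have $\log(u_k/u_{k+1})\le4/k$, and so
\[
\sum_{5\le k\le K}\E_X\sup_{I_k}Y_k^2\le\sum_{k\ge5}\Big(\frac2{15k^2}+\frac{4\sqrt8}{15k^3}\Big)+10^{-5}<0.048 .
\]

To compare signs at $u=u_{k+1}$, consider $Z_k=\hf(B_kM_{k,k+1}+B_{k+1}M_{k+1,k})/R$. Let $\bar m_k\ge0.96$ be the average of the two values of $m(0)$. The corresponding function $E$ is $\hf(\mathcal K_kE_{k,k+1}+\mathcal K_{k+1}E_{k+1,k})$. On $L^2[0,u]$ we have $\|\mathcal K_{k+1}-\mathcal K_k\|\le b_{k+1}u=0.1$. Hence $\|E\|\le(\sqrt{1/2}+0.05\sqrt{3/2})/(2k+1)$, and the proof of Lemma \ref{lem:error} gives
\[
\sum_{4\le k<K}\E_X(Z_k-\bar m_k)^2\le0.591\sum_{k\ge4}(2k+1)^{-2}<0.037 .
\]
We now use \eqref{eq:m} and Chebyshev's inequality. Outside an event of probability
\begin{equation}\label{eq:total}
0.999^{-2}\Big(0.483+\frac{0.048+0.037}{0.96^2}\Big)<0.577,
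\end{equation}
we have $B_kM_{k,k}/R\ge0.0009$ on $I_k$ for $4\le k\le K$, and $Z_k>0$ for $4\le k<K$.

In that case each $A_k$ has constant sign on $I_k$. If $A_k$ and $A_{k+1}$ had opposite signs at $u_{k+1}$, both terms of $Z_k$ would be negative. So all these signs agree, and we may suppose that they are positive. By \eqref{eq:ode},
\[
\big(e^{b_ku}A_k(u)\big)'=b_ke^{b_ku}A_{k-1}(u).
\]
Induction on $k$ now shows that $A_k>0$ on $[u_{k+1},\frac14]$ for all $k\le K$.

It remains to make this quantitative. Fix a large $k$ with $u_k<u_*/2$ and $\sum_{j>k}1/b_j<u_*/4$. The polynomial $M=M_{k,k}(u_k)$ has degree less than $\hf$, and $\hat\phi(\sigma)$ decays like $|\sigma|^{-k-1}$. By \eqref{eq:transfer} and the second bound of Lemma \ref{lem:euler}, $\limsup_X\E_XM^2$ is bounded independently of $\ee$.

Outside a further event of probability $0.001$ we therefore have $A_k(u_k)\gg|R|$. The differential equation then gives $A_k\ge2\eta|R|$ on $[u_k,\frac14]$, with $\eta$ independent of $K$ and $\ee$. For $j>k$ it gives
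\[
A_j(u)\ge\int_0^{u-u_k}b_je^{-b_jt}A_{j-1}(u-t)\,dt .
\]
A sum of independent exponential variables with rates $b_j$, $j>k$, is at most $u_*/2$ with probability at least $\hf$. Hence $A_K\ge\eta|R|$ on $[u_*,\frac14]$.
\end{proof}

\subsection{The role of the parameters}
Three constraints fix the numbers above. The number $0.49$ is below $\hf$ so that $\Lambda R^2\wT$ can be handled in Lemma \ref{lem:high}. The number $\frac14$ is then limited by the degree $0.49+2u$ of the mollified sum. The factor $10^7$ keeps $\wT$ short, at the price of the term $23.48$. The factor $\wT$ cannot be dropped. Without it, each of the roughly $\log\log X$ scales would add the same amount to \eqref{eq:total}, whereas with it the $k$-th interval adds only $O(k^{-2})$.

\section{The two ends: Proof of Proposition \ref{prop:ends}}

Put $Y=X^{1/1000}$ and $m_p=\E_4f(p)$. Thus $m_2=0$, $m_p=1$ for odd $p\le y$, and $m_p\asymp v_p^{-1/4}p^{-1/2}$ for $y<p\le Y$. Define
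\[
\bar F(s)=\prod_{p\le Y}\frac1{1-m_pp^{-s}}=\sum_n\frac{\bar f(n)}{n^s},\qquad
U(s)=\prod_{y<p\le Y}\frac{1-m_pp^{-s}}{1-\chi(p)p^{-s}}=\sum_n\frac{h(n)}{n^s}.
\]
Then $\bar f\ge0$, and $\chi=\bar f*h$ on $[1,Y]$. Let $U_Y(s)$ be the part of $U(s)$ with $n\le Y$.

Under $\E_4$, a product of values of $h$ has mean zero unless the product of the arguments is squarefull. Also $|h(n)|$ is at most the number of divisors of $n$. So \eqref{eq:transfer} gives, for $|a_n|\le1$, $M\le Y$ and $\Re s\ge\hf$,
\begin{equation}\label{eq:hmom}
\E_X\Big|\sum_{n\le M}a_nh(n)\Big|^8\ll M^4(\log3M)^C,\qquad\E_X|U_Y(s)|\ll\ell^C .
\end{equation}

\begin{lemma}\label{lem:events}
Let $\sigma_0$ be a large constant. With probability $1-O(1/\sigma_0)-o(1)$ the following hold.
\begin{enumerate}
\item[(a)] $|\sum_{n\le M}h(n)e(n\theta)|\le(\log3M)^CM^{1/2}(1+M\|\theta\|)^{1/4}$ for all $1\le M\le Y$ and all $\theta$.
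\item[(b)] $|(U'/U)(\hf+w)|\le(\ell|w|)^{1/100}/\Re w$ for $\Re w\ge\sigma_0/\ell$ and $|w|\le5$.
\item[(c)] $U(\hf+\sigma)\ge\ell^{-\sigma_0}$ for $\sigma\ge\sigma_0/\ell$.
\item[(d)] $|\sum_{Y<n\le q}\chi(n)e(n\theta)/n|\le Y^{-1/10}$ for all $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is trivial for $M\le y$. For dyadic $M\ge y$, partial summation reduces it to the points $\theta=j/M$, with a maximum over partial sums up to $M$. Completion removes the maximum at the cost of a logarithm. By \eqref{eq:hmom}, and with $C$ enlarged, the bound fails at $j/M$ with probability $\ll(1+|j|)^{-2}(\log M)^{-8}$. These probabilities add up to $o(1)$.

We have
\[
\frac{U'}{U}(\hf+w)=-\sum_{y<p\le Y}\frac{(\chi(p)-m_p)\log p}{p^{1/2+w}}+O\Big(\frac1{\Re w}\Big).
\]
By \eqref{eq:transfer}, its $400$-th moment is $\ll(\Re w)^{-400}$. Cover the region in (b) by discs with centres $w=2^a(1+ij/10)/\ell$ and radii $\Re w/2$, where $a,j$ are integers. By subharmonicity, (b) fails on such a disc with probability $\ll(2^a(1+|j|))^{-4}$. Summing gives (b). Also $\E_X\int_{\sigma_0/\ell}^2|(U'/U)(\hf+\sigma)|\,d\sigma\ll\log\ell$, which gives (c).

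For (d) it suffices to bound all partial sums of $\chi(n)e(n\theta)$ up to $M$ by $M^{0.85}$, for dyadic $M$ between $Y$ and $q$. For $M\ge X^{0.6}$ this follows from the P\'olya--Vinogradov bound $O(\sqrt q\log q)$. For smaller $M$, reduce to $M$ values of $\theta$ as above, and apply \cite{HB} to the fourth moment. The number of exceptional $d$ is $\ll X^{o(1)}(X+M^2)M^{-0.4}\ll X^{1-c}$, and \eqref{eq:holder} applies.
\end{proof}

Fix $\sigma_0$ large, and assume (a)--(d). Let $V(x)=(1-\cos2\pi x)/x$ and $t=q/N$. P\'olya's expansion \cite[Section 9.4]{MV} and (d) give
\[
S(N)=\frac{\sqrt q}{\pi t}\big(S^*(t)+O(tY^{-1/10})\big),\qquad S^*(t)=\sum_{n\le Y}\chi(n)V(n/t).
\]
We take $u_*$ so small that $e^{2u_*\ell}\le Y^{1/200}$. It then suffices to prove that $S(t)>0$ for integers $t\le e^{2u_*\ell}$, and that $S^*(t)\gg1$ for real $t$ with $2\le t\le e^{2u_*\ell}$. The next two lemmas do this, and so prove Proposition \ref{prop:ends}.

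\begin{lemma}
These bounds hold when $\log t\le2y^{0.1}$.
\end{lemma}

\begin{proof}
Let $\Psi(x)$ count the $y$-smooth integers up to $x$. By \cite[Th\'eor\`eme 2.4(i)]{BT}, $\Psi(x/m)\ll m^{-\alpha}\Psi(x)$ for $x\ge y$ and $m\ge1$, where $\alpha$ is the saddle point for $(x,y)$. In our range $\alpha\ge0.85$ by \cite{HT}. For $x<y$ the bound with exponent $0.85$ is trivial. It follows that, for a small fixed $\delta$, the interval $(\delta x,x]$ contains $\gg\Psi(x)$ odd $y$-smooth integers.

Write $n=am$, where $a$ is odd and $y$-smooth and $m$ has no prime factor up to $y$. The terms with $m=1$ contribute $\gg\Psi(t)$ to $S(t)$, and $\gg\Psi(t/2)$ to $S^*(t)$. Since $\sum_{y<p\le Y}m_pp^{-0.8}\ll1$, part (a) gives $\sum_{m\le M}\chi(m)e(m\theta)\ll M^{0.8}$ for $M\le Y$. So the other terms contribute
\[
\ll\sum_{a\le t/y}(t/a)^{0.8}\ll y^{-0.05}\Psi(t)
\]
to $S(t)$. By partial summation, their contribution to $S^*(t)$ is
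\[
\ll\sum_{a\le t/y}(t/a)^{0.8}+y^{-0.2}\sum_{a>t/y}\frac ta\ll y^{-0.05}(\log y)\,\Psi(t/2).
\]
In the last step we used that every smooth $a>t/2$ has a divisor in $(t/2y,t/2]$.
\end{proof}

\begin{lemma}
If $u_*$ is small in terms of $\sigma_0$, then outside a further event of probability $o(1)$ the bounds hold when $2y^{0.1}\le\log t\le2u_*\ell$.
\end{lemma}

\begin{proof}
Let $\varphi=\log\bar F$. Define $\alpha=\hf+\sigma$ by $-\varphi'(\alpha)=\lfloor\log t\rfloor$, so that $\alpha$ takes at most $\ell$ values. Since $-\varphi'(0.91)\ll y^{0.09}$ and $-\varphi'(\hf+\sigma_0/\ell)\gg\ell\sigma_0^{-3/4}$, we have $\sigma_0/\ell\le\sigma\le0.41$. We shall show that both sums are $\gg\ell^{-\sigma_0-2}\bar F(\alpha)t^\alpha$.

Let $H=\lfloor\ell^B\rfloor$, with $B$ large in terms of $\sigma_0$. For $x>0$, part (a) and partial summation give, uniformly in $M\le Y$,
\[
\sum_{xH<m\le M}h(m)V(m/x)\ll\ell^C\min\big(x,\,x^{3/4}\big)\max(1,xH)^{-1/4}\ll\ell^Cx^\alpha H^{-0.09}.
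\]
Take $x=t/a$ and sum against $\bar f(a)$. This shows that the terms $n>tH$ of $S^*(t)$ are negligible.

Both sums are thus reduced to $\sum\chi(n)V_0(n/t)$. Here $V_0$ is either $V1_{(0,H]}$, or the function that equals $1$ on $(0,1]$ and decreases linearly to $0$ on $[1,1+1/Y]$. Its Mellin transform satisfies $\widetilde V(s)\ll H^3\min(|s|^{-1},Y|s|^{-2})$ for $\hf\le\Re s\le2$. On $\Re s=\alpha$ we have $\widetilde V,\widetilde V'\ll1$, and $\widetilde V(\alpha)\gg1$. The sum equals
\[
\int_{(\alpha)}\bar F(s)U_Y(s)\widetilde V(s)t^s\,ds,\qquad s=\alpha+i\tau .
\]

We first remove the large values of $\tau$. With $W^2=\frac1{100}\log Y$, put
\[
\theta(s)=\frac W{\sqrt\pi}\int_{-1}^1e^{W^2(s-\alpha-ir)^2}dr,
\]
and split the integral according to $1=\theta+(1-\theta)$. For $|\tau|\le\hf$ we have $1-\theta\ll Y^{-c}$. For $|\tau|\ge\hf$ we use Lemma \ref{lem:zy}. Together with \eqref{eq:hmom} and Markov's inequality, this shows that with probability $1-o(1)$ the part with $1-\theta$ is $\ll\ell^{-B}\bar F(\alpha)t^\alpha$ for all our $t$.

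In the part with $\theta$ we may replace $U_Y$ by $U$ with error $O(Y^{-1/2})$, as one sees on the line $\Re s=2$. We then move the portion $|\tau|\ge3$ to that line. On the new contour $\theta\ll e^{-W^2}$ decays rapidly, and $U\ll X^{o(1)}$ by (b), so this portion is negligible. We are left with
\begin{equation}\label{eq:saddle}
\frac1{2\pi}\int_{-3}^3\bar F(s)U(s)\widetilde V(s)\theta(s)t^s\,d\tau .
\end{equation}

Put $\lambda=\max(\log y,1/\sigma)$ and $k=\varphi''(\alpha)/\lambda^2$. By the prime number theorem, the primes with $\log p\le2\lambda$ give a positive proportion of $\varphi''(\alpha)$. Moreover $|\varphi'''(s)|\ll k\lambda^3$, and
\[
\ell\gg k\gg\min\big((\ell\sigma)^{1/4},y^{0.08}\big)\gg(\ell\sigma)^{1/20}\ge\sigma_0^{1/20}.
\]
Let $D(\tau)=\log|\bar F(\alpha)/\bar F(s)|$, so that $D(\tau)\ge\sum_pm_pp^{-\alpha}(1-\cos(\tau\log p))$.

For $|\tau|\le1/\lambda$ we have $D(\tau)\gg k\lambda^2\tau^2$, while (b) gives $\log(U(s)/U(\alpha))\ll k^{1/5}\lambda|\tau|$. By Taylor's theorem, this range contributes
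\[
\big(1+O(k^{-1/5})\big)\frac{\bar F(\alpha)U(\alpha)\widetilde V(\alpha)t^\alpha}{\lambda\sqrt{2\pi k}}
\]
to \eqref{eq:saddle}.

For $1/\lambda\le|\tau|\le3$ we have $D(\tau)\gg(\ell|\tau|)^{1/20}+k^{1/20}$. If $|\tau|\le1/\log y$, this comes from the primes with $1\le|\tau|\log p\le2$ together with those up to $y$. Otherwise the primes in $(y/2,y]$ give $D(\tau)\gg y^{0.08}$. Integrating (b) along a path through $\Re w=\max(\sigma,|\tau|)$ gives $\log(U(s)/U(\alpha))\ll(\ell|\tau|)^{1/50}$. So this range contributes $\ll\ell^{-1}e^{-ck^{1/20}}\bar F(\alpha)U(\alpha)t^\alpha$.

As $\lambda\le\ell$ and $k$ is large, the first range dominates. Part (c) now gives the required lower bound.
\end{proof}

\end{document}
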